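\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3.4cm]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Area}{Area}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}

\title[Embeddings and positive currents]{Completeness of symplectic embedding obstructions from positive currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a star-shaped domain fails to embed into a symplectic manifold precisely when, for every almost complex structure adapted to a small copy of the domain, some closed positive current violates Gromov's area inequality. This holds in all dimensions and for all targets, and it accounts for the volume obstruction too. It is a form of Eliashberg's principle with currents in place of curves, and it identifies the Gromov width with a supremum of Seshadri constants. The same theorem determines how far a neighbourhood of any Liouville skeleton can be expanded.

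We use this to find arbitrarily large balls in the universal cover of a closed symplectically aspherical manifold, under an $\ell^1$ condition on the symplectic class. The condition is automatic for many fundamental groups, including all combable groups and all groups with quadratic Dehn function.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Let $(X,\omega)$ be a symplectic manifold of dimension $2n$ without boundary, not necessarily compact. Write $B(a)=\{\pi|z|^2\le a\}\subset\C^n$. The \emph{Gromov width} $w(X,\omega)$ is the supremum of those $a$ for which $B(a)$ embeds symplectically into $X$.

Gromov \cite{Gr} bounded the width as follows. If $B(a)$ embeds, one can choose a tame almost complex structure $J$ which is standard on the ball. A $J$-curve through the centre then has area at least $a$ times its multiplicity there. So curves of smaller area, if they exist for every $J$, prevent the embedding. For other domains one argues in the same way with punctured curves.

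The expectation that curves and volume are the only sources of obstructions is known as Eliashberg's principle, see \cite{Sch}. The evidence for it consists of embedding problems which have been solved completely. These include ball packings of rational and ruled four-manifolds \cite{MP,Bi}, embeddings of four-dimensional ellipsoids and concave toric domains \cite{McHofer,CG}, ball packings of tori and hyperk\"ahler manifolds \cite{LMS,EV}, and, very recently, ball packings of a ball in dimension at least six \cite{OA}. Each of these results concerns a special class of targets.

We prove a version of the principle with no restriction on the target or the dimension. The price is that curves are replaced by closed positive currents; we do not prove the principle for curves. The result can be used to construct embeddings, because in some situations currents are easy to exclude. Corollary~\ref{cor:groups} is an application whose statement involves neither currents nor almost complex structures.

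\subsection{Holomorphic cycles}
Let $(W,\lambda)$ be a Liouville domain of dimension $2n$, possibly disconnected. Let $\widehat W$ be its completion, $Z$ the Liouville vector field and $\psi^t$ its flow. The complement of the skeleton $K=\bigcap_{t>0}\psi^{-t}(W)$ is a symplectization:
$$
\widehat W\setminus K=(0,\infty)_s\times\partial W,\qquad \lambda=s\alpha,
$$
where $\alpha=\lambda|_{\partial W}$. We put $s=0$ on $K$ and $W_a=\{s\le a\}$. If $W\subset\C^n$ is star-shaped, then $K=\{0\}$ and $W_a=\sqrt a\,W$. In particular $W_a=B(a)$ for $W=B(1)$.

\begin{defin}
A \textbf{germ} of $W$ in $X$ is a symplectic embedding of some $W_\epsilon$ into $X$, two embeddings being identified if they agree near $K$. The germ \textbf{extends beyond} $a$ if it is represented by a symplectic embedding of $W_{a'}$ for some $a'>a$.
\end{defin}

For a star-shaped domain, a germ is just a Darboux chart. Given a germ, we regard $W_\epsilon$ as a subset of $X$.

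\begin{defin}\label{def:adapted}
An $\omega$-tame almost complex structure $J$ on $X\setminus K$ is \textbf{adapted} if, for some $\epsilon>0$, both $ds\wedge\alpha$ and $d\alpha$ are non-negative on all complex lines tangent to $W_\epsilon\setminus K$.
\end{defin}

Let $G\to X\setminus K$ be the bundle of $J$-complex lines in the tangent spaces. A $2$-form $\eta$ defines a function on $G$:
$$
\widehat\eta\,(\C v)=\frac{\eta(v,Jv)}{\omega(v,Jv)}.
$$
Thus $\eta$ tames $J$ exactly when $\widehat\eta>0$.

\begin{defin}
Let $J$ be adapted. A \textbf{$J$-cycle} is a finite positive Borel measure $\mu$ on $G$ such that $\int\widehat{d\beta}\,d\mu=0$ for every $1$-form $\beta$ with compact support in $X\setminus K$. Its \textbf{area} and its \textbf{action} are
$$
\Area(\mu)=\mu(G),\qquad \nu(\mu)=\lim_{t\to0}\frac{\mu\{s\le t\}}{t}.
$$
\end{defin}

The limit exists by Lemma~\ref{lem:action}. The functional $\eta\mapsto\int\widehat\eta\,d\mu$ is a closed positive current of bidimension $(1,1)$. A proper $J$-curve of finite area in $X\setminus K$ gives a $J$-cycle. If the curve converges to Reeb orbits at $K$, the action is the sum of their periods. For a ball with its standard complex structure, the action is the Lelong number at the centre.

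Here is our main theorem.

\begin{thm}\label{thm:main}
For every germ of a Liouville domain in $X$ and every $a>0$, exactly one of the following holds.
\begin{enumerate}
\item The germ extends beyond $a$.
\item For every adapted $J$ there is a non-zero $J$-cycle $\mu$ with $\Area(\mu)\le a\,\nu(\mu)$.
\end{enumerate}
\end{thm}

That (1) excludes (2) is Gromov's argument. Our contribution is the converse: a single $J$ without obstructing cycles produces an embedding.

\begin{cor}\label{cor:star}
Let $W$ be a finite disjoint union of compact star-shaped domains in $\C^n$, with smooth boundaries transverse to the radial direction. Then $W$ has no symplectic embedding into $X$ if and only if, for every choice of Darboux charts at distinct points and every adapted $J$, there is a non-zero $J$-cycle with $\Area(\mu)\le\nu(\mu)$.
\end{cor}

\begin{proof}
The domain embeds if and only if some germ extends beyond $1$. Now apply Theorem~\ref{thm:main}.
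\end{proof}

\begin{example}
Let $L\subset X$ be a closed Lagrangian submanifold with a Riemannian metric, and let $W=D^*L$. Theorem~\ref{thm:main} says that the supremal radius of a Weinstein neighbourhood of $L$ is the best constant in the inequality $\Area\ge a\nu$, as the germ and $J$ vary. This inequality is an analogue of the reverse isoperimetric inequality of Groman--Solomon \cite{GS} and Duval \cite{Du}.
\end{example}

\begin{rem}
The duality between taming forms and positive currents is due to Sullivan \cite{Su}; see also Harvey--Lawson \cite{HL}, and McDuff \cite{McConvex} for its use in recognizing hypersurfaces of contact type. McDuff and Polterovich \cite{MP} obtained balls by concentrating a taming form at a point and applying Moser's argument. Our proof joins these two ideas. The duality is applied on the open manifold $X\setminus K$, and it supplies the form which in earlier work comes from K\"ahler geometry or from inflation along curves.
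\end{rem}

\subsection{Seshadri constants}
Take $W=B(1)$. Fix a Darboux chart centred at $x\in X$, and a tame $J$ on $X$ which is standard in this chart near $x$. Such a $J$ is adapted. Put
$$
\varepsilon(J,x)=\inf\left\{\frac{\Area(\mu)}{\nu(\mu)}:\ \mu\text{ is a $J$-cycle with }\nu(\mu)>0\right\}\in(0,\infty].
$$
On a polarized projective manifold, the corresponding infimum over curves is Demailly's Seshadri constant \cite{De}. It is a lower bound for the Gromov width by \cite{MP}. With currents, the bound holds on every symplectic manifold, and it is sharp.

\begin{cor}\label{cor:seshadri}
We have $w(X,\omega)=\sup\varepsilon(J,x)$, where the supremum is over all charts and all $J$ as above.
\end{cor}

\begin{proof}
If $a<\varepsilon(J,x)$, then Item (2) of Theorem~\ref{thm:main} fails, so $B(a)$ embeds. If $a<w(X,\omega)$, choose $J$ to be standard on an embedded $B(a)$. Then $\varepsilon(J,x)\ge a$ by Lemma~\ref{lem:action}.
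\end{proof}

\begin{cor}\label{cor:volume}
Suppose $X$ is closed. For every $J$ as above there is a non-zero $J$-cycle with
$$
\nu(\mu)\ge\Big(\int_X\omega^n\Big)^{-1/n}\Area(\mu).
$$
\end{cor}

\begin{proof}
For volume reasons the germ does not extend beyond $(\int_X\omega^n)^{1/n}$.
\end{proof}

\begin{rem}
Thus volume is not a separate obstruction in Theorem~\ref{thm:main}. This also shows that the cycles in Item (2) cannot always be curves: a very general complex torus of dimension at least two contains no curves, but Corollary~\ref{cor:volume} applies to it.
\end{rem}

\subsection{Aspherical manifolds}
Let $(M,\omega)$ be closed and connected, with fundamental group $\Gamma$ and universal cover $\widetilde M$. By Hopf's theorem, $H^2(\Gamma;\R)$ is the subspace of $H^2(M;\R)$ consisting of the classes which vanish on spheres. We call $M$ \emph{symplectically aspherical} if $[\omega]$ lies in this subspace. Then $\widetilde M$ has infinite volume and contains no closed holomorphic curves, so Eliashberg's principle suggests a positive answer to the following.

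\begin{question}\label{q:cover}
Does the universal cover of a closed symplectically aspherical manifold have infinite Gromov width?
\end{question}

To exclude currents as well as curves, we strengthen asphericity slightly.

\begin{defin}
A class in $H^2(\Gamma;\R)$ is \textbf{$\ell^1$-aspherical} if it vanishes on the image of the map
$$
H_2(\Gamma;\ell^1\Gamma)\to H_2(\Gamma;\R)
$$
induced by summation $\ell^1\Gamma\to\R$.
\end{defin}

\begin{thm}\label{thm:cover}
Suppose that some almost complex structure on $M$ is tamed both by $\omega$ and by a closed $2$-form $\sigma$ whose class is $\ell^1$-aspherical. Then $(\widetilde M,\omega)$ has infinite Gromov width.
\end{thm}

The basic case is $\sigma=\omega$, when the hypothesis is purely topological. It often follows from asphericity alone.

\begin{prop}\label{prop:groups}
Let $\Gamma$ be finitely presented. The $\ell^1$-aspherical classes form a linear subspace of $H^2(\Gamma;\R)$. It contains all bounded classes and all products of classes of degree one. It is the whole of $H^2(\Gamma;\R)$ in each of the following cases.
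\begin{enumerate}
\item $\Gamma$ is (synchronously) combable.
\item $\Gamma$ has at most quadratic Dehn function.
\item $\Gamma$ is the fundamental group of a closed orientable aspherical $3$-manifold.
\item $\Gamma$ has a finite two-dimensional classifying space and its second $\ell^2$-Betti number vanishes.
\item $\Gamma$ is a finite direct product of groups of these kinds.
\end{enumerate}
\end{prop}

The list contains hyperbolic, CAT(0) and automatic groups, as well as torsion-free one-relator groups \cite{DL}.

\begin{cor}\label{cor:groups}
Let $M$ be a closed symplectically aspherical manifold whose fundamental group has a finite index subgroup as in Items (1)--(5) above. Then:
\begin{itemize}
\item $\widetilde M$ contains symplectic balls of every size;
\item if $\pi_1(M)$ is residually finite, the finite covers of $M$ have unbounded Gromov width.
\end{itemize}
\end{cor}

\begin{proof}
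For the first claim, apply Theorem~\ref{thm:cover} and Proposition~\ref{prop:groups} to a finite cover. A closed ball in $\widetilde M$ meets only finitely many of its translates. It therefore embeds in the quotient by any subgroup which avoids the corresponding non-trivial deck transformations. This gives the second claim.
\end{proof}

\begin{rem}
The answer to Question~\ref{q:cover} was known for K\"ahler manifolds of non-positive curvature, whose universal covers are standard by McDuff \cite{McKahler}. For projective manifolds with large algebraic fundamental group, G.~Di Cerbo and L.~Di Cerbo \cite{DD} found finite covers with arbitrarily large Seshadri constants. There is also an elementary case. If $\omega$ has a primitive of at most linear growth on $\widetilde M$, then the Liouville flow is complete and expands any small ball. Item (2) can be handled in this way, using Appendix~\ref{app}. The groups in Items (3) and (4) can have exponential Dehn function.
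\end{rem}

\begin{example}
Let $(M,\sigma)$ be a closed symplectic submanifold of a torus, or of a product of manifolds $Y\times S^1$ with $Y$ an orientable aspherical $3$-manifold. The class $[\sigma]$ is $\ell^1$-aspherical, since this property is preserved by pullback. Taming is an open condition, so Theorem~\ref{thm:cover} applies to every closed form $\omega$ which is $C^0$-close to $\sigma$. Such a form need not be exact on $\widetilde M$.
\end{example}

\begin{rem}
We do not answer Question~\ref{q:cover} in full. Classes which are not $\ell^1$-aspherical exist, see Example~\ref{ex:nilpotent}, and for them we cannot exclude non-compact cycles of finite area.
\end{rem}

\subsection*{Structure of the paper}
Section~\ref{sec:action} expresses the action of a cycle as the integral of a singular $2$-form. Section~\ref{sec:duality} contains the duality argument and the proof of Theorem~\ref{thm:main}. In Section~\ref{sec:summable} we relate cycles on $\widetilde M$ to group homology, and prove Theorem~\ref{thm:cover} and Proposition~\ref{prop:groups}. Appendix~\ref{app} contains a lemma about quadratic Dehn functions.

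\subsection*{Convention}
When we say that a compact domain in $\C^n$ embeds, we mean that a neighbourhood of it embeds.

\section{Cycles near a skeleton}\label{sec:action}

\subsection{Adapted structures and profiles}
Let $R$ be the Reeb vector field of $\alpha$. Call $J$ \emph{cylindrical} if it sends $\partial_s$ to a positive multiple of $R$ and restricts to a $d\alpha$-compatible complex structure on $\ker ds\cap\ker\alpha$. Then $ds\wedge\alpha$ and $d\alpha$ are non-negative on complex lines, and $d\lambda$ tames $J$. The standard complex structure on a punctured ball is an example. The space of tame complex structures on a symplectic vector space is contractible. So if $W_{a'}\subset X$ and $\epsilon<a'$, there is an adapted $J$ which is cylindrical on $W_\epsilon\setminus K$.

For the rest of this section, fix an adapted $J$ and a number $\epsilon$ as in Definition~\ref{def:adapted}. Over $W_\epsilon\setminus K$, put $p=\widehat{ds\wedge\alpha}$ and $q=\widehat{d\alpha}$. For any function $f(s)$,
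\begin{equation}\label{eq:pq}
p\ge0,\qquad q\ge0,\qquad p+sq=1,\qquad \widehat{d(f\alpha)}=f'p+fq.
\end{equation}

Choose $0<\epsilon_0<\epsilon$ and a smooth function $\chi(s)$ with compact support in $[0,\epsilon)$ which equals $1$ on $[0,\epsilon_0]$. Define
$$
\theta=d(\chi(s)\alpha),
$$
extended by zero to $X\setminus K$. Then $\widehat\theta=q\ge0$ on $\{s\le\epsilon_0\}$.

The form $\theta$ is singular along $K$, and we smooth it as follows. For $0<\delta<1$, choose a smooth concave function $g$ on $[0,\infty)$ with $g(u)=u$ for $u\le1-\delta$ and $g(u)=1$ for $u\ge1+\delta$. Thus $0\le g'\le1$ and $0\le g(u)\le u$. For $r>0$ with $(1+\delta)r\le\epsilon_0$, put
$$
\lambda_{r,\delta}=g(s/r)\chi(s)\,\alpha,\qquad \theta_{r,\delta}=d\lambda_{r,\delta}.
$$
Since $\lambda_{r,\delta}=\lambda/r$ for $s\le(1-\delta)r$, it extends to a smooth compactly supported form on $X$. By \eqref{eq:pq},
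\begin{equation}\label{eq:profile}
\begin{cases}
\widehat\theta_{r,\delta}=1/r, & s\le(1-\delta)r,\\
0\le\widehat\theta_{r,\delta}\le1/r, & s\le(1+\delta)r,\\
\widehat\theta_{r,\delta}=\widehat\theta, & \text{outside }W_{(1+\delta)r}.
\end{cases}
\end{equation}

Finally, fix a smooth non-decreasing function $\kappa$ which equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$.

\subsection{Action}
The next lemma is Lelong's monotonicity formula, written for a general Liouville domain.

\begin{lem}\label{lem:action}
For every $J$-cycle $\mu$, the function $t\mapsto\mu\{s\le t\}/t$ is non-decreasing on $(0,\epsilon)$. In particular $\nu(\mu)$ exists, and $\Area(\mu)\ge\epsilon\,\nu(\mu)$. Moreover, $\widehat\theta$ is $\mu$-integrable and
$$
\int\widehat\theta\,d\mu=-\nu(\mu).
$$
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:stokes}
\int\widehat\theta_{r,\delta}\,d\mu=0.
\end{equation}
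Let $0<2\tau<(1-\delta)r$. The form $\kappa(s/\tau)\lambda_{r,\delta}$ has compact support in $X\setminus K$, so its differential integrates to zero. It differs from $\lambda_{r,\delta}$ by $f\alpha$, where $f=(1-\kappa(s/\tau))s/r$. We have $|f'|\le C$ and $|f|\le Cs$ with $C$ independent of $\tau$. Hence $|\widehat{d(f\alpha)}|\le C$ by \eqref{eq:pq}. This function is supported in $\{0<s\le2\tau\}$, whose measure tends to zero with $\tau$. This proves \eqref{eq:stokes}.

For $0<t<\epsilon_0$ put
$$
I(t)=-\int_{\{t<s\le\epsilon\}}\widehat\theta\,d\mu.
$$
This function is right-continuous. It is non-decreasing because $\widehat\theta\ge0$ on $\{s\le\epsilon_0\}$. Taking $r=t/(1+\delta)$ in \eqref{eq:profile} and \eqref{eq:stokes}, we get
$$
\frac{\mu\{s\le(1-\delta)r\}}{r}\le\int_{\{s\le t\}}\widehat\theta_{r,\delta}\,d\mu=I(t)\le\frac{\mu\{s\le t\}}{r}.
$$
Letting $\delta\to0$ gives $\mu\{s<t\}\le tI(t)\le\mu\{s\le t\}$. Apply the left inequality at $t'>t$ and let $t'$ decrease to $t$. We find $\mu\{s\le t\}=tI(t)$.

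Since $\epsilon_0<\epsilon$ was arbitrary, this proves monotonicity on $(0,\epsilon)$. The last assertion follows by monotone convergence as $t\to0$.
\end{proof}

\section{Duality and inflation}\label{sec:duality}

\subsection{Separation}
We need Sullivan's alternative \cite{Su} in an inhomogeneous form which is valid on an open manifold.

\begin{lem}\label{lem:HB}
Let $h$ be a continuous function on $G$ with compact support. At least one of the following holds.
\begin{itemize}
\item There is a $1$-form $\beta$ with compact support in $X\setminus K$ such that $1+h+\widehat{d\beta}>0$ on $G$.
\item There is a $J$-cycle $\mu$ with $\Area(\mu)=1$ and $\int h\,d\mu\le-1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $C_0(G)$ be the Banach space of continuous functions on $G$ which tend to zero at infinity. The fibres of $G$ are compact, so the functions $\widehat{d\beta}$ form a linear subspace $V\subset C_0(G)$. Consider the convex set
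$$
U=\{f\in C_0(G):\ 1+h+f>0\text{ everywhere}\}.
$$
It contains $-h$. It is open, because a positive continuous function which tends to $1$ at infinity has positive infimum.

Suppose that the first statement fails, so that $U\cap V=\emptyset$. By the Hahn--Banach and Riesz theorems, there is a finite signed measure $\mu$ which annihilates $V$ and satisfies $\int f\,d\mu>0$ for all $f\in U$. In particular $\mu\ne0$.

If $f\in C_0(G)$ is non-negative, then $-h+tf\in U$ for all $t>0$, so $\int f\,d\mu\ge0$. Thus $\mu$ is positive, and it is a $J$-cycle. Normalize its area to be $1$. For any compactly supported continuous function $0\le\rho<1$ we have $-h-\rho\in U$, so $\int h\,d\mu<-\int\rho\,d\mu$. Now let $\rho$ increase to $1$.
\end{proof}

We would like to take $h=a\widehat\theta$, but this function does not have compact support and may be unbounded. So we truncate it. Put
$$
\tau_j=2^{-j}\epsilon_0,\qquad h_j=a\,\kappa(s/\tau_j)\,\widehat\theta,\qquad j\ge1.
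$$
The cutoff only acts where $\widehat\theta\ge0$. Therefore $h_1\le h_2\le\dots$, and $h_j\to a\widehat\theta$ pointwise. By Lemma~\ref{lem:action}, every $J$-cycle satisfies
\begin{equation}\label{eq:limit}
\lim_{j\to\infty}\int h_j\,d\mu=-a\,\nu(\mu).
\end{equation}

\begin{lem}\label{lem:beta}
Suppose that $\Area(\mu)>a\,\nu(\mu)$ for every non-zero $J$-cycle. Then for some $j$ there is a $1$-form $\beta$ with compact support in $X\setminus K$ such that $1+h_j+\widehat{d\beta}>0$.
\end{lem}

\begin{proof}
Otherwise, Lemma~\ref{lem:HB} gives $J$-cycles $\mu_j$ of area $1$ with $\int h_j\,d\mu_j\le-1$. Since $C_0(G)$ is separable, a subsequence converges in the weak-$*$ topology to a positive measure $\mu$ of mass at most $1$. The limit annihilates $V$, so it is a $J$-cycle.

For $j\ge i$ we have $\int h_i\,d\mu_j\le\int h_j\,d\mu_j\le-1$. As $h_i\in C_0(G)$, it follows that $\int h_i\,d\mu\le-1$ for every $i$. So $\mu\ne0$, and \eqref{eq:limit} gives $a\,\nu(\mu)\ge1\ge\Area(\mu)$. This contradicts the hypothesis.
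\end{proof}

\subsection{Inflating the skeleton}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose (1) holds, so that $W_{a'}\subset X$ for some $a'>a$. Choose $a<\epsilon<a'$ and an adapted $J$ which is cylindrical on $W_\epsilon\setminus K$. By Lemma~\ref{lem:action}, every non-zero $J$-cycle satisfies
$$
a\,\nu(\mu)\le\frac a\epsilon\Area(\mu)<\Area(\mu).
$$
So (2) fails.

Now suppose (2) fails for some adapted $J$. Take $j$ and $\beta$ from Lemma~\ref{lem:beta}. Choose $r>0$ so small that $2r\le\tau_j$ and $\beta$ vanishes on $W_{2r}$. Then choose $0<\delta<1$ so small that
$$
a':=(1-\delta)(a+r)>a.
$$
Consider the smooth compactly supported $1$-form $\gamma=\beta+a\lambda_{r,\delta}$ on $X$, and put
$$
\omega_t=\omega+t\,d\gamma,\qquad 0\le t\le1.
$$

We claim that all these forms are symplectic. On $\{s\le(1+\delta)r\}$ we have $h_j=0\le a\widehat\theta_{r,\delta}$. Elsewhere $h_j\le a\widehat\theta=a\widehat\theta_{r,\delta}$. Hence
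$$
\widehat\omega_1=1+\widehat{d\beta}+a\widehat\theta_{r,\delta}\ge1+\widehat{d\beta}+h_j>0.
$$
So $\omega_1$ tames $J$ on $X\setminus K$, and by convexity so does each $\omega_t$. On the neighbourhood $W_{r'}$ of $K$, where $r'=(1-\delta)r$, we have
$$
\gamma=\frac ar\,\lambda,\qquad \omega_t=\Big(1+\frac{ta}r\Big)d\lambda.
$$
This proves the claim.

Define $Y_t$ by $\iota_{Y_t}\omega_t=-\gamma$. This vector field has compact support, and its flow $\varphi_t$ satisfies $\varphi_t^*\omega_t=\omega$. On $W_{r'}$,
$$
Y_t=-\frac{a}{r+ta}\,Z.
$$
The flow therefore maps $W_{r'}$ into itself, and on this set $\varphi_1=\psi^{-\log c}$, where $c=1+a/r$.

Since $cr'=a'$, the Liouville flow of $\widehat W$ gives a diffeomorphism $\psi^{-\log c}\colon W_{a'}\to W_{r'}$. It pulls $\omega_1=c\,d\lambda$ back to $d\lambda$. Hence
$$
\varphi_1^{-1}\circ\psi^{-\log c}\colon(W_{a'},d\lambda)\to(X,\omega)
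$$
is a symplectic embedding. On $W_{r'}$ it agrees with the given germ. So (1) holds.
\end{proof}

\section{Summable cycles}\label{sec:summable}

\subsection{Reminder on group homology}
We use the homogeneous complex. A class in $H^2(\Gamma;\R)$ is represented by a function $c\colon\Gamma^3\to\R$ which is invariant under left translation and satisfies $\delta c=0$. From now on $\delta$ denotes the simplicial coboundary. For instance,
$$
\delta b(g,h,k)=b(h,k)-b(g,k)+b(g,h).
$$
We may assume that $c$ is alternating. The non-invariant cochain $b_0(g,h)=c(1,g,h)$ satisfies $\delta b_0=c$.

A $2$-chain with coefficients in $\ell^1\Gamma$ is a summable function $z$ on $\Gamma^3$ supported on finitely many $\Gamma$-orbits. It is a cycle if and only if $\sum z\,\delta b=0$ for every finitely supported $b$ on $\Gamma^2$. In that case we call $z$ a \emph{summable cycle}. The class of $c$ is $\ell^1$-aspherical if and only if $\sum z\,c=0$ for all summable cycles.

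\subsection{From currents to group homology}
Equip $\widetilde M$ with a metric lifted from $M$. A $2$-current of finite mass on $\widetilde M$ can be evaluated on any bounded continuous $2$-form.

\begin{prop}\label{prop:current}
Let $\sigma$ be a closed $2$-form on $M$ whose class is $\ell^1$-aspherical, and let $\tilde\sigma$ be its lift. Then $T(\tilde\sigma)=0$ for every closed $2$-current $T$ of finite mass on $\widetilde M$.
\end{prop}

\begin{proof}
If $\beta$ and $d\beta$ are both bounded, then $T(d\beta)=0$. To see this, multiply $\beta$ by compactly supported cutoff functions which tend to $1$ and whose differentials tend uniformly to zero. Consequently $T(\tilde\sigma)$ depends only on the class of $\sigma$ in $H^2(M;\R)$.

Choose a smooth compactly supported function $\phi\ge0$ on $\widetilde M$ whose translates $\phi_g=\phi\circ g^{-1}$ sum to $1$. The assignment
$$
f\mapsto\sum f(g_0,\dots,g_m)\,\phi_{g_0}\,d\phi_{g_1}\wedge\dots\wedge d\phi_{g_m}
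$$
is an equivariant chain map from functions on $\Gamma^{m+1}$ to $m$-forms on $\widetilde M$, because $\sum d\phi_g=0$. It preserves constants, so on invariants it induces the canonical map $H^*(\Gamma;\R)\to H^*(M;\R)$. We may thus assume that $\tilde\sigma$ is the image of a cocycle $c$ representing $[\sigma]$. Put
$$
z(g,h,k)=T(\phi_g\,d\phi_h\wedge d\phi_k).
$$
This function is supported on finitely many orbits, since $\phi$ has compact support. It is summable, since $\sum\phi_g|d\phi_h||d\phi_k|$ is bounded and $T$ has finite mass. For finitely supported $b$,
$$
\sum z\,\delta b=T\Big(d\sum b(g,h)\,\phi_g\,d\phi_h\Big)=0.
$$
So $z$ is a summable cycle, and $T(\tilde\sigma)=\sum z\,c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Let $J$ be tamed by $\omega$ and $\sigma$. We first make $J$ and $\omega$ standard near a point $x\in M$. Choose coordinates $\zeta\in\C^n$ centred at $x$ in which $J(0)$ is standard. In these coordinates replace $J(\zeta)$ by $J(\kappa(|\zeta|/\tau)\zeta)$. For small $\tau$ this is a $C^0$-small change, so both forms still tame $J$. Now $J$ is standard near $x$.

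Let $\omega_{\mathrm{st}}$ be the standard form in these coordinates. Near $x$, write $\omega_{\mathrm{st}}-\omega=d\xi$ with $|\xi|\le C|\zeta|$. Take a cutoff function $0\le\rho\le1$ which equals $1$ near $x$ and is supported where $J$ is standard. By taking $\rho$ to be a slowly varying function of $\log|\zeta|$, we can make $|\zeta||d\rho|$ uniformly as small as we like. Then
$$
\omega+d(\rho\xi)=(1-\rho)\omega+\rho\,\omega_{\mathrm{st}}+d\rho\wedge\xi
$$
tames $J$. By Moser's argument it is symplectomorphic to $\omega$, so we may use it in place of $\omega$.

Lift everything to $X=\widetilde M$. One lift of the chart, centred at $\tilde x$, is a germ of the ball, and $J$ is adapted to it. Let $\mu$ be a $J$-cycle and put $T(\eta)=\int\widehat\eta\,d\mu$. Since $M$ is compact, $|\widehat\eta|\le C|\eta|$ pointwise, so $T$ is a current of finite mass on $\widetilde M$.

We check that $T$ is closed across $\tilde x$. Let $\beta$ be a compactly supported $1$-form on $\widetilde M$. After subtracting the differential of a compactly supported function, we may assume that $\beta$ vanishes at $\tilde x$. Then $d((1-\kappa(|\zeta|/\tau))\beta)$ is bounded independently of $\tau$. It is supported in $\{|\zeta|\le2\tau\}$, whose $\mu$-measure tends to zero with $\tau$. The rest of $\beta$ has compact support in $\widetilde M\setminus\{\tilde x\}$. Hence $T(d\beta)=0$.

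Proposition~\ref{prop:current} now gives $T(\tilde\sigma)=0$. Since $\sigma$ tames $J$, this forces $\mu=0$. So Item (2) of Theorem~\ref{thm:main} fails for every $a$, and the germ extends beyond every $a$.
\end{proof}

\subsection{Examples of groups}

\begin{proof}[Proof of Proposition~\ref{prop:groups}]
The $\ell^1$-aspherical classes form a subspace by definition. A homomorphism $\Gamma\to\Gamma'$ induces a map $\ell^1\Gamma\to\ell^1\Gamma'$ compatible with summation, so these classes are preserved by pullback.

Let $c$ be a cocycle and $z$ a summable cycle. Choose a finite symmetric generating set so large that all triples in the support of $z$ have diameter at most $1$ in the word metric. Call pairs and triples of diameter at most $1$ \emph{short}. By dominated convergence, $\sum z\,\delta b=0$ whenever $b$ is bounded on short pairs. Taking $b=b_0$ deals with bounded classes. More generally, a second use of dominated convergence gives $\sum z\,c=0$ if there are cochains $b_j$ such that:
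\begin{itemize}
\item each $b_j$ is bounded on short pairs;
\item on short triples, the $\delta b_j$ are bounded uniformly in $j$ and converge pointwise to $c$.
\end{itemize}

\emph{Item} (1). Let $\rho_j(g)$ be the position at time $j$ of the combing path from $1$ to $g$. Each map $\rho_j\colon\Gamma\to\Gamma$ has finite image, and $\rho_j(g)=g$ for large $j$. The fellow traveller property says that these maps are uniformly Lipschitz. Put $b_j(g,h)=c(1,\rho_jg,\rho_jh)$. Then $b_j$ takes finitely many values, and
$$
\delta b_j(g,h,k)=c(\rho_jg,\rho_jh,\rho_jk).
$$
An invariant function is bounded on triples of bounded diameter, so both conditions hold.

Products of classes of degree one are pulled back from the free abelian group $H_1(\Gamma;\Z)/\text{torsion}$, which is combable. So they are $\ell^1$-aspherical for every $\Gamma$.

\emph{Item} (2). Lemma~\ref{lem:linear} gives $b$ with $\delta b=c$ and $|b(g,h)|\le C(1+|g|)$ on short pairs. Put $\chi_j(g)=\max(0,1-|g|/j)$ and $b_j(g,h)=\chi_j(g)b(g,h)$. Then $b_j$ is bounded on short pairs, and
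$$
\delta b_j(g,h,k)=\chi_j(g)\,c(g,h,k)+(\chi_j(h)-\chi_j(g))\,b(h,k).
$$
On short triples the last term vanishes unless $|h|\le j$, and its absolute value is at most $C(1+|h|)/j$. So it is uniformly bounded and tends to zero pointwise.

\emph{Item} (3). By Poincar\'e duality it suffices to show that $H^1(\Gamma;\ell^1\Gamma)\to H^1(\Gamma;\R)$ is zero. The module of all functions on $\Gamma$ is acyclic. So a $1$-cocycle with values in $\ell^1\Gamma$ has the form $g\mapsto gf-f$ for some function $f\colon\Gamma\to\R$. Put $E_t=\{f>t\}$. Then
$$
gf-f=\int_\R(\mathbf 1_{gE_t}-\mathbf 1_{E_t})\,dt,\qquad \int_\R\#(gE_t\,\triangle\,E_t)\,dt=\|gf-f\|_1<\infty.
$$
Thus, for almost every $t$, the set $gE_t\,\triangle\,E_t$ is finite for all $g$. Since $\Gamma$ has one end, such an $E_t$ is finite or cofinite. In either case the values of $\mathbf 1_{gE_t}-\mathbf 1_{E_t}$ sum to zero. By Fubini's theorem, so do the values of $gf-f$.

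\emph{Item} (4). Here $H_2(\Gamma;\ell^1\Gamma)$ is the space of summable cellular $2$-cycles in the universal cover of the classifying space. These cycles are square-summable. The space of square-summable $2$-cycles has von Neumann dimension zero, so it is zero.

\emph{Item} (5). By the K\"unneth formula, a class of degree two on a product is a sum of classes pulled back from the factors and of products of classes of degree one.
\end{proof}

\begin{example}\label{ex:nilpotent}
Young \cite{Yo} constructed finitely generated torsion-free nilpotent groups of arbitrarily large class with quadratic Dehn function. Let $\langle S\mid\mathcal R\rangle$ be a finite presentation of such a group of class at least $3$. We may assume that $S$ contains a non-trivial element $y$ of the last non-trivial term of the lower central series. Put $\Gamma=\langle S\mid\mathcal R,y\rangle$. The Euler class of this central extension is represented by the cellular cochain which is $1$ on the cell of the relator $y$ and $0$ on the cells of $\mathcal R$.

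The element $y^{2^j}$ is represented by a word $w_j$ of length $O(2^{j/3})$, with $w_0=y$. These words are loops in the Cayley complex of $\Gamma$. The quadratic Dehn function gives chains $D_j$, made of $O(2^{2j/3})$ cells from $\mathcal R$, with $\partial D_j=2w_j-w_{j+1}$. Let $D$ be the cell bounding $w_0$. Then
$$
D-\sum_{j\ge0}2^{-j-1}D_j
$$
is a summable cellular cycle on which the Euler class takes the value $1$. So this class is not $\ell^1$-aspherical.
\end{example}

\appendix
\section{Primitives of linear growth}\label{app}

The relation between isoperimetric inequalities and the growth of primitives goes back to Sullivan and Gromov, see Sikorav \cite{Si}. We include a proof of the discrete statement used above.

\begin{lem}\label{lem:linear}
Let $\Gamma$ be finitely presented, with at most quadratic Dehn function. Fix a word metric $d$, and let $c$ be an invariant alternating $2$-cocycle. Then there is $b\colon\Gamma^2\to\R$ with $\delta b=c$ and $|b(g,h)|\le C(1+|g|)$ whenever $d(g,h)\le1$.
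\end{lem}

\begin{proof}
For an edge path $P=(g_0,\dots,g_l)$ in the Cayley graph, put
$$
b_0(P)=\sum_{i<l}c(1,g_i,g_{i+1}),\qquad \|P\|=\sum_{i<l}(1+|g_i|).
$$
We call $\|P\|$ the weight of $P$. If $P$ is closed, the cocycle identity shows that $b_0(P)$ does not change when $1$ is replaced by any other element of $\Gamma$. So $b_0(P)$ is invariant under translations of $P$. A closed path of length $l$ is a sum of $O(l^2)$ translates of relators and their inverses. Hence $|b_0(P)|\le C_0l^2$.

We claim that every closed path satisfies
\begin{equation}\label{eq:weighted}
|b_0(P)|\le C_1\|P\|,\qquad C_1=180\,C_0.
\end{equation}
Cut $P$ into consecutive arcs, so that an arc starting at an element of norm $m$ has length $\lfloor m/2\rfloor+1$. Call these arcs full; a shorter arc may remain at the end. If there is no full arc, then every vertex has norm at least $l$, so $\|P\|\ge l^2$ and we are done.

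Otherwise join each cutting point to $1$ by a geodesic. This writes $P$ as a sum of closed paths, one for each arc. An arc starting at norm $m$ gives a closed path of length at most $3(m+1)$, which contributes at most $9C_0(m+1)^2$. A full arc has weight at least $(m+1)^2/4$, so its contribution is at most $36C_0$ times its weight. For the remaining arc, $m+1$ is at most twice its value for the preceding arc. So it contributes at most $144C_0$ times the weight of that arc. This proves \eqref{eq:weighted}.

Let $f(g)$ be the infimum of $C_1\|P\|-b_0(P)$ over all paths $P$ from $1$ to $g$. It is finite: close up $P$ by a fixed path and apply \eqref{eq:weighted}. Appending an edge from $g$ to $h$ gives
$$
b(g,h):=c(1,g,h)+f(h)-f(g)\le C_1(1+|g|).
$$
The same formula defines $b$ on all of $\Gamma^2$. It is antisymmetric and satisfies $\delta b=c$. Exchanging $g$ and $h$, we get $|b(g,h)|\le C_1(2+|g|)$ whenever $d(g,h)\le1$.
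\end{proof}

\end{document}
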